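\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, enumitem, fullpage}
\usepackage[OT2,T1]{fontenc}
\newcommand{\textcyr}[1]{{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont #1}}
\newcommand{\Sha}{{\mbox{\textcyr{Sh}}}}
\newcommand{\Be}{{\mbox{\textcyr{B}}}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\frakq}{{\mathfrak q}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
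\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Prob}{Prob}
\numberwithin{equation}{section}

\title{Integral representations of Galois groups with restricted ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If the Galois group $G_S(k)$ of a number field $k$ with ramification restricted to a finite set $S$ is finitely generated, then the first cohomology of its modules grows linearly with their dimension. We prove this linear bound for the reductions of all tamely ramified integral representations, with no hypothesis on the image, and we prove it up to a logarithm when wild ramification is allowed. To do so, we extend the classical bounds for regulators and class numbers to all algebraic tori, uniformly in the dimension. As applications, we bound the number of Galois orbits needed to span a Mordell--Weil group over an arbitrary Galois extension, and the number of generators of solvable quotients of $G_S(k)$ with bounded prime divisors.
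\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a number field, $S$ a finite set of its places, and $G_S(k)$ the Galois group of the largest extension of $k$ unramified outside $S$. Shafarevich \cite{Sha} asked whether $G_S(k)$ is topologically finitely generated. Liu \cite{Liu} proved that if it is, then it is finitely presented, so the whole problem lies in the generators.

If $G_S(k)$ has $r$ generators, then every finite $\F_\ell[G_S(k)]$-module $A$ satisfies
\begin{equation}\label{eq:linear}
\dim H^1(G_S(k),A)\le r\dim A .
\end{equation}
Conversely, \eqref{eq:linear} bounds the number of generators of every solvable quotient. For tame sheaves on a curve over a finite field, such an inequality comes from the Grothendieck--Ogg--Shafarevich formula. Over a number field, the usual substitute is Minkowski's bound for the class number of the field cut out by $A$. That bound involves the degree of this field, which can exceed $(\dim A)!$ even when $A$ lifts to $\Z$.

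In this paper we prove an inequality of the geometric shape for all modules that lift to $\Z$. A \emph{$G_S(k)$-lattice} is a free $\Z$-module $M$ of finite rank with an action of a finite quotient of $G_S(k)$. Let $\frakq(M)$ be the Artin conductor of the representation of $G_\Q$ induced from $M$.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every $k$ and $S$, every $G_S(k)$-lattice $M$ of rank $d$ and every prime $\ell$,
\[
\dim H^1(G_S(k),M/\ell M)\le C\,(|S|+[k:\Q])\,d+\frac{\log\frakq(M)}{\log\ell}.
\]
The right-hand side is $O_{k,S}(d)$ if $M$ is tamely ramified, and it is $O_{k,S}(d\log 2d)$ in all cases.
\end{theorem}

We deduce this from the following theorem on tori. For $T=\Res_{K/\Q}\mathbb G_m$, its two parts are, up to the constants, Zimmert's bound for the regulator of $K$ and the Minkowski--Landau bound for its class number.

\begin{theorem}\label{thm:tori}
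Let $T$ be an algebraic torus over $\Q$ of dimension $d$, with character lattice $M$, regulator $R_T$ and class number $h_T$.
\begin{enumerate}
\item\label{it:reg} We have $R_T\ge c^{\,d}$ for an absolute constant $c>0$.
\item\label{it:class} For every $\epsilon>0$ we have $h_T\,|\Sha(T)|\le C_\epsilon^{\,d}\,\frakq(M)^{1/2+\epsilon}$, where $C_\epsilon$ depends only on $\epsilon$.
\end{enumerate}
\end{theorem}

Our first application concerns arbitrary Galois extensions. Write $\rd(L)$ for the root discriminant of $L$.

\begin{theorem}\label{thm:MW}
Let $B$ be an abelian variety over $k$. For every finite Galois extension $L/k$, the $\Q[\Gal(L/k)]$-module $B(L)\otimes\Q$ is generated by $O_{k,B}(1+\log\rd(L))$ elements. Equivalently, each irreducible character $\chi$ occurs in $B(L)\otimes\C$ at most $O_{k,B}(\chi(1)(1+\log\rd(L)))$ times.
\end{theorem}

The second concerns generators and relations. For a set $\Sigma$ of primes, a \emph{$\Sigma$-group} is a finite group whose order has all its prime factors in $\Sigma$.

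\begin{theorem}\label{thm:pres}
Let $\Sigma$ be a finite set of primes. There is a set $\Pi$ of primes of density one, disjoint from $\Sigma$, such that the following hold with implied constants depending on $k$, $S$ and $\Sigma$.
\begin{enumerate}
\item\label{it:wild} Every solvable $\Sigma$-group $G$ that is a quotient of $G_S(k)$ is generated by $O(\log\log 3|G|)$ elements.
\end{enumerate}
Assume in addition that no place of $S$ lies above $\Sigma$.
\begin{enumerate}[resume]
\item\label{it:Cl} If $L/k$ is Galois and unramified outside $S$, and $\Gal(L/k)$ is a $\Sigma$-group, solvable or not, then the $\Pi$-part of $\Cl(L)$ is generated by $O(1)$ elements as a Galois module.
\item\label{it:fp} Let $K$ be the maximal prosolvable pro-$\Sigma$ extension of $k$ unramified outside $S$, and $K'$ the maximal pronilpotent pro-$\Pi$ extension of $K$ unramified outside $S$. Then $\Gal(K'/k)$ is finitely presented.
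\end{enumerate}
\end{theorem}

\subsection{Method of the proof}

By duality, $H^1(G_S(k),M/\ell M)$ is controlled by Liu's group $\Be_S(k,M/\ell M)$. By Kummer theory, this group is controlled by $h_T|\Sha(T)|$, where $T$ is the torus with character lattice $M$. The class number formula then leaves two problems. We need a lower bound for $R_T$ and an upper bound for an Artin $L$-function at $s=1$, and in each we may lose only a constant factor per dimension.

Section~\ref{sect:reg} treats the regulator. Units of $T$ are homomorphisms from $M$ to the units of a splitting field. We evaluate many small units, all congruent to $1$ modulo a fixed prime $p$, at independent Gaussian random points of $M$, and take the determinant. It is divisible by a high power of $p$, and a comparison of its second and fourth moments gives a contradiction. The difficulty is to show that the determinant does not vanish. We obtain this from diagonal dominance of a Gram matrix, using the bound for covering radii of stable lattices that follows from the solution of the slicing problem.

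Sections~\ref{sect:maj} and \ref{sect:L} treat the $L$-function, which is not known to be holomorphic. Using the classification of finite simple groups, we dominate a fixed power of $|\chi|/\chi(1)$, for a primitive character $\chi$, by a combination of monomial characters with small mean. Positivity then reduces the problem to Hecke $L$-functions. We prove Theorems~\ref{thm:main} and \ref{thm:tori} in Section~\ref{sect:proof}, and the applications in Section~\ref{sect:app}.

\subsection{Previous works}

The pro-$\ell$ completion of $G_S(k)$ is finitely presented by the work of Shafarevich and Koch (see \cite[Ch.~X]{NSW}). Liu's theorem builds on Lubotzky's cohomological formula for the number of relations \cite{Lub}. Harbater \cite{Har} conjectured a quantitative form of finite generation for tame extensions of $\Q$, and Pollak \cite{Pol} proved special cases. Pagano and Shusterman \cite{PS} showed that random models for these groups are almost surely finitely generated.

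Tsimerman \cite{Tsi} and Ullmo--Yafaev \cite{UY} estimated the product $h_TR_T$, with constants depending on the dimension. Cho, Lemke Oliver and Zaman \cite{CLZ} bounded Artin $L$-functions at $s=1$, with constants depending on the Galois group. Exponential lower bounds are due to Zimmert \cite{Zim} for regulators of number fields, and to Friedman--Skoruppa \cite{FS} for relative regulators. Theorem~\ref{thm:MW} has the shape suggested by Mestre's conditional rank bounds \cite{Mes}; see \cite{Ell} for bounds over function fields.

Several ideas below are borrowed. The determinant in Section~\ref{sect:reg} is of the kind used by Bombieri--Pila \cite{BP} and Heath-Brown \cite{HB}, and the Gaussian estimates go back to Banaszczyk \cite{Ban}. The use of Heilbronn characters in Section~\ref{sect:L} is due to Stark \cite{Sta}; see \cite{MR} for twisted versions.

\subsection{Further questions}

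We do not answer Shafarevich's question, and three obstacles remain. The first is the factor $\log d$ for wild ramification, which reflects the true size of the conductor. The second is that a simple module need not occur in a lattice of comparable rank. Examples are a character of large order with values in $\F_\ell^\times$, and the natural module of $\mathrm{SL}_d(\F_\ell)$. The third is that \eqref{eq:linear} says nothing about non-abelian chief factors.

\section{Notation and Preliminaries}

Implied constants are absolute unless indicated otherwise. The letter $c$ denotes a positive absolute constant that may change from line to line, and $\EE$ denotes an average.

\subsection{Conductors}

Let $L/K$ be a Galois extension of number fields with group $G$. For a character $\chi$ of $G$, put
\[
\frakq(\chi)=D_K^{\chi(1)}N\mathfrak f(\chi),\qquad \calQ(\chi)=[K:\Q]\chi(1)+\log\frakq(\chi),
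\]
where $D_K$ is the absolute discriminant and $\mathfrak f$ the Artin conductor. The function $\calQ$ is additive and invariant under induction, and we extend it linearly. By Artin's formula there are numbers $a(g)\ge0$ with
\[
\log\frakq(\chi)=\chi(1)\log D_K+\sum_{g\ne1}a(g)\re(\chi(1)-\chi(g)).
\]
Comparison with the regular character gives
\begin{equation}\label{eq:rd}
\log\frakq(\chi)\le2[K:\Q]\chi(1)\log\rd(L).
\end{equation}
If $\theta$ is a nonnegative combination of characters with $\theta(1)=1$, and $C\ge1$, the same formula gives
\begin{equation}\label{eq:compare}
1-\re\theta\le C\Big(1-\frac{\re\chi}{\chi(1)}\Big)\ \text{ on } G\quad\Longrightarrow\quad\calQ(\theta)\le C\,\frac{\calQ(\chi)}{\chi(1)}.
\end{equation}

\begin{lemma}\label{lem:cond}
A $G_S(k)$-lattice $M$ of rank $d$ satisfies $\log\frakq(M)\ll_{k,S}d\log2d$. If it is tamely ramified, then $\log\frakq(M)\ll_{k,S}d$.
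\end{lemma}

\begin{proof}
Fix a finite place $v\in S$ above $p$, and let $G_0\supseteq G_1\supseteq\cdots$ be its ramification groups in the field cut out by $M$. The conductor exponent is at most $du$, where $u=\sum_{G_i\ne1}|G_i|/|G_0|$. In the tame case $u\le1$.

Otherwise let $J\subseteq G_1$ be the last nontrivial group. It acts nontrivially on some irreducible constituent of $(M\otimes\C)|_{G_1}$. This constituent is induced from a linear character $\psi$ of a subgroup of index at most $d$ in the $p$-group $G_1$. The values of $\psi$ are eigenvalues of integer matrices of size $d$, so $\psi$ has order at most $2d$. Hence $H=\ker\psi$ has index at most $2d^2$ in $G_1$, and it does not contain $J$.

Put $e=[G_0:H]$. Each nontrivial $G_i$ is normal in $G_0$ and not contained in $H$, so it has no fixed point on $G_0/H$. The conductor exponent of this permutation representation is therefore at least $eu/2$. It equals the different exponent of a totally ramified extension of degree $e$, which is at most $e-1+e\,v(e)$. Thus $u\le2+2v(e)\ll_k\log2d$.
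\end{proof}

\subsection{Euclidean lattices}\label{ss:lattices}

For a Euclidean lattice $\Lambda$, let $\det\Lambda$ be its covolume in its span and $\mu(\Lambda)$ its covering radius. We call $\Lambda$ \emph{stable} if $\det\Lambda=1$ and all sublattices have determinant at least $1$. An extension of a stable lattice by a stable lattice is stable.

Every lattice has a unique \emph{canonical filtration} $0=\Lambda_0\subset\Lambda_1\subset\cdots\subset\Lambda$ in which $\Lambda_i/\Lambda_{i-1}$ is $\delta_i$ times a stable lattice and $\delta_1<\delta_2<\cdots$. Also $\mu(\Lambda)^2\le\mu(\Lambda')^2+\mu(\Lambda/\Lambda')^2$ for a saturated sublattice $\Lambda'$. See \cite{RS} for these facts.

Regev and Stephens-Davidowitz \cite[\S6]{RS} proved that a stable lattice of rank $j$ has covering radius $O(L_j\sqrt j)$, where $L_j$ is the largest isotropic constant of a symmetric convex body of dimension at most $j$. Klartag and Lehec \cite{KL} proved that $L_j$ is bounded. So there is an absolute constant $c_0\ge2$ with
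\begin{equation}\label{eq:cover}
\mu(\Lambda)\le c_0\sqrt{\rk\Lambda}\qquad\text{for every stable }\Lambda .
\end{equation}

\subsection{Tori}\label{ss:tori}

Let $T$ be a torus over $\Q$ with character lattice $M$, split by a Galois field $L\subset\C$ with group $G$. Let $\tau\in G$ be complex conjugation. The class group of $T$ is the quotient of $T(\mathbb A_f)$ by $T(\Q)$ and the maximal compact subgroup, and $h_T$ is its order. The group $\Sha(T)$ consists of the everywhere locally trivial classes in $H^1(\Q,T)$.

The unit group of $T$ is $U=\Hom_G(M,\calO_L^\times)$, and $w_T$ is the order of its torsion subgroup. The regulator is $R_T=|\det(\log|u_i(x_j)|)|$, where $(u_i)$ is a basis of $U$ modulo torsion and $(x_j)$ is a basis of $M^\tau/M^G$.

Shyr's formula \cite{Shyr} expresses $h_TR_T$ as the product of $w_T$, the Tamagawa number, the leading coefficient $L^*(1,M)$ of the Artin $L$-function, and the square root of the quasi-discriminant. The Tamagawa number is $|H^1(G,M)|/|\Sha(T)|$ by \cite{Ono}. The quasi-discriminant is at most $\frakq(M)$ by \cite[Prop.~3.1]{UY}. Therefore
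\begin{equation}\label{eq:CNF}
h_T\,|\Sha(T)|\,R_T\le w_T\,|H^1(G,M)|\,L^*(1,M)\,\frakq(M)^{1/2}.
\end{equation}

\section{Regulators of algebraic tori}\label{sect:reg}

We keep the notation of \S\ref{ss:tori} and put $d=\rk M$. The first lemma is presumably known.

\begin{lemma}\label{lem:H1}
For every subgroup $H$ of $G$ we have $|H^1(H,M)|\le2^d$.
\end{lemma}

\begin{proof}
Since $H^1(H,M^H)=0$, we may replace $M$ by $M/M^H$ and assume $M^H=0$. Then $H^1(H,M)=\widetilde M/M$, where $\widetilde M=\{x\in M\otimes\R: x-gx\in M\text{ for all }g\in H\}$. Choose an invariant inner product. For $y$ in the Voronoi cell of $M$ and $x\in\widetilde M$,
\[
\langle y,x\rangle=\EE_g\langle y,x-gx\rangle\le\tfrac12\EE_g\|x-gx\|^2=\|x\|^2 .
\]
So $y/2$ lies in the Voronoi cell of $\widetilde M$. Now compare volumes.
\end{proof}

\begin{lemma}\label{lem:metric}
There is a $G$-invariant inner product on $M\otimes\R$ for which $M$ is stable and $\det M^G=1$.
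\end{lemma}

\begin{proof}
Choose a chain of saturated $G$-sublattices that contains $M^G$ and whose successive quotients are irreducible over $\Q$. Give each quotient an invariant inner product of determinant $1$. Its canonical filtration is $G$-invariant, so the quotient is stable. Split the chain equivariantly over $\R$ and take the orthogonal sum.
\end{proof}

\begin{lemma}\label{lem:cong}
For every odd prime $p$, there is a torsion-free subgroup $U'\subseteq U$ of index at most $(2p+2)^d$ such that $u(x)\equiv1\pmod{p\calO_L}$ for all $u\in U'$ and $x\in M$.
\end{lemma}

\begin{proof}
Let $\calT$ be the N\'eron model of finite type of $T$ over $\Z_p$. Then $U\subset\calT(\Z_p)$, and we let $U'$ be the kernel of $U\to\calT(\F_p)$. The identity component of the special fibre is the product of a torus and a unipotent group, so it has at most $(p+1)^d$ rational points. There are $|H^1(I,M)|$ geometric components, where $I$ is an inertia group \cite{Xar}. Lemma~\ref{lem:H1} now bounds the index.

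Each $x\in M$ gives a map $T\to\Res_{L/\Q}\mathbb G_m$, which extends to $\calT\to\Res_{\calO_L/\Z}\mathbb G_m$ over $\Z_p$. This gives the congruence, and the congruence excludes torsion.
\end{proof}

Fix the inner product of Lemma~\ref{lem:metric}. Fix once and for all a prime $p>e^{11000}$, and take $U'$ as in Lemma~\ref{lem:cong}. Define $\xi:U\to M\otimes\R$ by $\langle\xi(u),x\rangle=\log|u(x)|$. Then $\xi(U)$ is a full lattice in the orthogonal complement of $M^G$ in $M^\tau\otimes\R$, and $\xi$ identifies $U'$ with a lattice $\Lambda$. We have
\begin{equation}\label{eq:RT}
R_T=\det\xi(U)\,\frac{\det M^\tau}{\det M^G}\ge(2p+2)^{-d}\det\Lambda .
\end{equation}

\begin{proposition}\label{prop:slope}
Let $\Lambda'$ be a nonzero step of the canonical filtration of $\Lambda$. Suppose that it has rank $j$ and that its last quotient is $\delta$ times a stable lattice. Then $\delta>4c_0^{-2}\sqrt{j/d}$.
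\end{proposition}

\begin{proof}
Suppose not. Put $\rho=c_0\delta\sqrt j$, $r=4^j$ and $t=\rho^2/16j$. By \S\ref{ss:lattices},
\[
\mu(\Lambda')\le\rho,\qquad t\,\mu(M)^2\le c_0^4\delta^2d/16\le j .
\]
By comparing volumes, a maximal $3\rho$-separated subset of the ball of radius $12\rho$ in $\Lambda'\otimes\R$ has at least $r$ points. Move $r$ of them to nearest points of $\Lambda'$. We obtain $u_1,\dots,u_r\in U'$ such that the vectors $\xi_a=\xi(u_a)\in\Lambda'$ satisfy
\[
\|\xi_a\|\le13\rho,\qquad\|\xi_a-\xi_b\|\ge\rho\quad(a\ne b).
\]
Let $x,x_1,\dots,x_r$ be independent random points of $M$, each with law proportional to $e^{-t\|x\|^2}$. Consider the random algebraic integer
\[
\Delta=\det\big(u_a(x_b)\big)_{1\le a,b\le r}\in\calO_L .
\]

\emph{Step 1: the Gaussian.} Put $Z(y)=\sum_{m\in M}e^{-t\|m-y\|^2}$. Poisson summation gives $Z(y)\le Z(0)$. Pairing $m$ with $-m$ gives $Z(y)\ge e^{-t\|y\|^2}Z(0)$. Since $Z$ is $M$-periodic, it follows that $Z(y)\ge e^{-t\mu(M)^2}Z(0)$ for every $y$. Completing the square, we get
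\begin{equation}\label{eq:gauss}
e^{\|\eta\|^2/4t-j}\le\EE\,e^{\langle\eta,x\rangle}\le e^{\|\eta\|^2/4t}\qquad(\eta\in M\otimes\R).
\end{equation}

\emph{Step 2: two moments.} Let $\Gamma_{ab}=\EE\,u_a(x)\overline{u_b(x)}$. We have $\Gamma_{aa}\ge1$ by Jensen's inequality. For $a\ne b$, \eqref{eq:gauss} gives
\[
\frac{|\Gamma_{ab}|}{\sqrt{\Gamma_{aa}\Gamma_{bb}}}\le\exp\Big(j-\frac{\|\xi_a-\xi_b\|^2}{4t}\Big)\le e^{-3j}\le\frac1{2r}.
\]
So $\Gamma$, rescaled to have diagonal $1$, has all eigenvalues at least $1/2$. Hence
\[
\EE|\Delta|^2=r!\det\Gamma\ge2^{-r}.
\]
On the other hand, expand $\Delta$ and use the triangle inequality in $L^4$. By \eqref{eq:gauss},
\[
\EE|\Delta|^4\le(r!)^4\prod_ae^{4\|\xi_a\|^2/t}\le r^{4r}e^{10816\,jr}.
\]
Therefore $\EE|\Delta|^4\le e^{11000\,jr}\,\EE|\Delta|^2$.

\emph{Step 3: divisibility.} Let $v_1,\dots,v_j\in U'$ correspond to a basis of $\Lambda'$. Write $u_a=\prod_iv_i^{n_{ai}}$ and $v_i(x)=1+pz_i(x)$ with $z_i(x)\in\calO_L$. In $\calO_L\otimes\Z_p$ we have
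\[
u_a(x)=\sum_{\alpha\in\Z_{\ge0}^j}p^{|\alpha|}\prod_i\binom{n_{ai}}{\alpha_i}\prod_iz_i(x)^{\alpha_i}.
\]
By the Cauchy--Binet formula, $\Delta$ is a convergent sum over sets of $r$ distinct multi-indices, and each term is divisible by $p^{\sum|\alpha|}$. There are $\binom{2j-1}{j}\le r/2$ multi-indices with $|\alpha|<j$. So $p^{jr/2}$ divides $\Delta$.

\emph{Step 4: conjugates.} Put $Y=|G|^{-1}\sum_{g\in G}|g\Delta|^2$. By Step 3 and the inequality of the means, either $Y=0$ or $Y\ge p^{jr}$. The $u_a$ are $G$-equivariant and the law of $x$ is $G$-invariant, so every $g\Delta$ has the same law as $\Delta$. Hence
\[
\EE|\Delta|^4\ge\EE\,Y^2\ge p^{jr}\,\EE\,Y=p^{jr}\,\EE|\Delta|^2 .
\]
This contradicts Step 2 and the choice of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}\eqref{it:reg}]
Apply Proposition~\ref{prop:slope} to each step of the filtration. Since $c_0\ge2$ and $\rk\Lambda\le d$,
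\[
\det\Lambda\ge\prod_{j=1}^{d}4c_0^{-2}\sqrt{j/d}\ge\big(4c_0^{-2}e^{-1/2}\big)^d .
\]
Now use \eqref{eq:RT}.
\end{proof}

\section{Majorants of primitive characters}\label{sect:maj}

Let $G$ be a finite group. A character is \emph{monomial} if it is a sum of characters induced from linear characters. Let $\calM$ be the convex hull of the functions $\psi/\psi(1)$ with $\psi$ monomial. This set is closed under products. The mean over $G$ of an element of $\calM$ is at most its mean over any subgroup.

\begin{definition}
Let $\chi$ be an irreducible character of $G$ and put $f=|\chi|/\chi(1)$. For positive integers $b$ and $C$, a \emph{$(b,C)$-majorant} of $\chi$ is a real-valued $\theta\in\calM$ with
\[
f^b\le C\theta\qquad\text{and}\qquad1-\theta\le C(1-f).
\]
We write $\kappa(\theta)$ for the mean of $\theta$, and $\overline G$ for the projective image of $\chi$.
\end{definition}

A real-valued $\theta\in\calM$ with $f^b\le\theta$ is a $(b,b)$-majorant. In particular, $1$ is always a $(1,1)$-majorant.

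\begin{proposition}\label{prop:maj}
Let $\chi$ be a faithful primitive irreducible character of $G$ of degree $d>1$. Then one of the following holds.
\begin{enumerate}[label=(\alph*)]
\item\label{it:a} The character $\chi$ has a $(b,C)$-majorant $\theta$ with $b,C\ll1$ and $\kappa(\theta)^{1/b}\log|\overline G|\ll1$.
\item\label{it:b} We have $\chi=(\pi-1)\chi_2$, where $\pi$ is a transitive permutation character of degree $m\ge5$, and $\chi_2$ is an irreducible character whose projective image has order at most $e^m$.
\end{enumerate}
\end{proposition}

\subsection{Preparation for the proof}

View $G$ as a group of unitary operators on a space $V$, and let $Z$ be its centre. For a subgroup $U$, put
\[
\gamma_U(g)=\EE_{x\in U}\,\chi(x^{-1}gxg^{-1})/d .
\]
This is the squared normalized Hilbert--Schmidt norm of the projection of $g$ to the commutant of $U$. Hence $f^2=\gamma_G\le\gamma_U\le\gamma_{U'}\le1$ whenever $U'\subseteq U$.

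Let $F$ be the Fitting subgroup and $E_1,\dots,E_t$ the components of $G$. The generalized Fitting subgroup $F^*=FE_1\cdots E_t$ is a central product, and its centralizer is $Z$. By primitivity, every abelian normal subgroup of $G$ is central. So $F$ has class at most $2$ and centre $Z$, and $\chi$ vanishes on $F\setminus Z$. It follows that $\gamma_F$ is the normalized character of the conjugation action of $G$ on the linear span of $F$. This action is monomial, so $\gamma_F\in\calM$. The mean of $\gamma_F$ over $F$ is $1/w_0$, where $w_0=|F/Z|$.

Again by primitivity, $V|_{F^*}$ is a multiple of one irreducible representation $V_0\otimes V_1\otimes\cdots\otimes V_t$. Here $V_j$ affords a faithful character $\phi_j$ of $E_j$ for $j\ge1$. Conjugation by $g\in G$ is implemented on this tensor product by a unitary operator that permutes the factors. The squared absolute value of its normalized trace is $\gamma_{F^*}(g)$. A cycle of $a\ge2$ factors containing $V_j$ contributes at most $\phi_j(1)^{2-2a}\le\phi_j(1)^{-a}$. Therefore
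\begin{equation}\label{eq:product}
f(g)^2\le\gamma_F(g)\prod_{j=1}^t\gamma_j(g),\qquad
\gamma_j(g)=\begin{cases}\gamma_{E_j}(g)&\text{if $g$ normalizes $E_j$},\\ \phi_j(1)^{-1}&\text{otherwise.}\end{cases}
\end{equation}

Let $\overline E_j$ be the simple quotient of $E_j$. Put $w_j=m$ if $\overline E_j=A_m$. Otherwise put $w_j=q^{l}$ if $\overline E_j$ is of Lie type of rank $l$ over $\F_q$, and $w_j=2$ if it is sporadic. We will use the following results.
\begin{enumerate}[label=(\roman*)]
\item\label{it:LS} For groups of Lie type, every nontrivial irreducible character of $E_j$ has degree at least $w_j^c$ \cite{LS}. So every proper subgroup has index at least $w_j^c$.
\item\label{it:LT} An irreducible character $\phi$ of a quasisimple group $E$ of Lie type satisfies $|\phi(y)|\le\phi(1)^{1-c\log|y^E|/\log|E|}$. If $E$ is classical with natural module of large dimension $N$, then $|\phi(y)|\le\phi(1)^{1-c\sigma/N}$, where $\sigma$ is the codimension of the largest eigenspace of $y$ over the algebraic closure \cite[Thm.~A and \S5]{LT}.
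\item\label{it:MS} For large $m$, an irreducible character $\phi$ of $S_m$ satisfies $|\phi(y)|\le\phi(1)^{1-c\log(m/\fix^+y)/\log m}$, where $\fix^+y=\max(1,\fix y)$ \cite{MS}.
\item\label{it:Ras} Fix $r$ and let $m$ be large. An irreducible character of $A_m$ of degree less than $m^r$ is the restriction of a character of $S_m$ whose partition has first row at least $m-r$ \cite{Ras}. For $m\ge5$, faithful irreducible characters of $2.A_m$ have degree at least $2^{(m-3)/2}$, by Schur's degree formula.
\end{enumerate}

\begin{lemma}\label{lem:component}
There is an absolute integer $b$ with the following property. For each $j$ there is a random subgroup $H_j$ of $G$, containing $C_G(E_j)$, such that
\[
\gamma_j(g)^b\le\Prob(g\in H_j)\ \text{ for all }g\in G,\qquad\kappa_j:=\EE_{x\in E_j}\Prob(x\in H_j)\le w_j^{-c}.
\]
If $\overline E_j=A_m$ and $\phi_j(1)\ge(m-1)^r$, where $m$ is large in terms of the positive integer $r$, then we can arrange that $\kappa_j\le m^{-r/2}$.
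\end{lemma}

\begin{proof}
Drop the index $j$. In each case we take $H=G$ with a probability $\alpha\ge\phi(1)^{-b}$, which deals with the elements that do not normalize $E$. With probability $1-\alpha$ we take $H$ to be a random subgroup $H'$ of $N_G(E)$. Let $g$ normalize $E$ and induce the automorphism $a$. We must show that
\begin{equation}\label{eq:goal}
\gamma_E(g)^b\le\alpha+(1-\alpha)\Prob(g\in H'),\qquad\text{where }\gamma_E(g)=\EE_{x\in E}\,\phi(x^{-1}a(x))/\phi(1).
\end{equation}

\emph{Groups of bounded order.} Take $\alpha=1/2$ and $H'=C_G(E)$. If $a\ne1$ then $\gamma_E(g)<1$, since $\phi$ is faithful. There are finitely many triples $(E,\phi,a)$, so suitable $b$ and $c$ exist. We may now assume that $|E|$ is large.

\emph{Lie type of bounded rank.} Take $\alpha=1/w$ and $H'=C_G(E)$. By \ref{it:LS} and \ref{it:LT}, we have $|\phi(y)|/\phi(1)\le w^{-c}$ for noncentral $y$. If $a\ne1$, the $x$ for which $x^{-1}a(x)$ is central form a proper subgroup. So $\gamma_E(g)\le2w^{-c}$, which suffices.

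\emph{Classical groups of large rank.} Let the natural module be $\F_q^N$, and put $\varepsilon=q^{-N/2}$. Let $\Omega$ be the set of its singular one-dimensional subspaces; in the linear case all subspaces count as singular. Write $\fpr(y)$ for the proportion of $\Omega$ fixed by $y\in E$, and let $\sigma$ be as in \ref{it:LT}.

By \ref{it:LS} and \ref{it:LT}, we have $|\phi(y)|/\phi(1)\le q^{-c\sigma}$. If $1\le\sigma\le N/4$, the largest eigenspace is defined over $\F_q$. By Warning's theorem it contains at least $q^{N-\sigma-2}$ singular vectors, so $\fpr(y)\ge q^{-4\sigma}$. Thus, for large enough $b$ and all $y\in E$,
\begin{equation}\label{eq:inner}
\big(|\phi(y)|/\phi(1)\big)^b\le\max(\varepsilon,\fpr(y))\le\varepsilon+(1-\varepsilon)\fpr(y).
\end{equation}

Identify each $\omega\in\Omega$ with its stabilizer in $E$. Then $\iota(\omega)=a^{-1}(\omega)$ lies in $\Omega$ or, in the linear case, may be the stabilizer of a hyperplane. The element $x^{-1}a(x)$ fixes $\omega$ exactly when $x\iota(\omega)=\iota(x\omega)$. Suppose $\iota(\omega)\ne\omega$. By Witt's theorem, the orbit of $\iota(\omega)$ under the stabilizer of $\omega$ has at least $q^{N/2}$ elements. Conditioning on $x\omega$, we see that this event has probability at most $\varepsilon$ for uniform $x\in E$.

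Let $H'$ be the normalizer in $N_G(E)$ of a uniform element of $\Omega$, and put $P=\Prob(g\in H')$. We have shown that $\EE_x\fpr(x^{-1}a(x))\le P+(1-P)\varepsilon$. By \eqref{eq:inner} and Jensen's inequality,
\[
\gamma_E(g)^b\le1-(1-\varepsilon)^2(1-P).
\]
So \eqref{eq:goal} holds with $\alpha=2\varepsilon$, and $\kappa\le2\varepsilon+|\Omega|^{-1}\le w^{-c}$.

\emph{Alternating groups.} Let $\phi(1)\ge(m-1)^r$; this always holds with $r=1$. Regard $a$ as an element of $S_m$. We claim that, for $m$ large in terms of $r$,
\begin{equation}\label{eq:alt}
\gamma_E(g)\le(\fix^+a/m)^{cr}.
\end{equation}
Granting this, take $\alpha=m^{-r}$, and let $H'$ be the stabilizer of $r$ independent uniform points. Then \eqref{eq:goal} holds and $\kappa\ll_rm^{-r}$, as required.

If $\phi$ extends to $S_m$, then $\gamma_E(g)=|\phi(a)/\phi(1)|^2$, and \eqref{eq:alt} follows from \ref{it:MS}.

Suppose next that $E=A_m$ and $\phi$ does not extend. Then $a\in A_m$, because $a$ fixes $\phi$. The ratio $\phi(a)/\phi(1)$ equals the corresponding ratio for the irreducible character $\Ind_{A_m}^{S_m}\phi$, to which \ref{it:MS} applies, unless $a$ has distinct odd cycle lengths. In that case $|\phi(a)|^2\le|C_{S_m}(a)|\le m^{\sqrt m}$. The partition of $\phi$ is self-conjugate. Either it contains a hook $(i+1,1^i)$ with $i\ge m^{2/3}$, or all its hook lengths are at most $3m^{2/3}$. In both cases $2\phi(1)\ge2^{m^{2/3}}$, and \eqref{eq:alt} follows.

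Finally let $E=2.A_m$, and let $a$ move $\sigma>0$ points. It suffices to prove $\gamma_E(g)\le2^{-c\sigma}$, since this is at most $(\fix^+a/m)^r$ for large $m$. If $\sigma\ge15$, choose a set $X$ of at least $\sigma/3$ points that is disjoint from $aX$. Let $U$ be the preimage in $E$ of its alternating group. The perfect groups $U$ and $a(U)$ commute. Decompose $V$ under $U\times a(U)$ and use orthogonality. By \ref{it:Ras} we get $\gamma_U(g)\le2^{3-|X|}\le2^{-\sigma/8}$. If $\sigma<15$, let $X$ instead be a set of $15$ points containing the support of $a$. The argument for groups of bounded order, applied to each constituent of $V|_U$, gives $\gamma_U(g)\le1-c$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:maj}}

Choose the $H_j$ independently, and put
\[
\theta(g)=\gamma_F(g)\cdot\EE_{h\in G}\Prob\big(hgh^{-1}\in H_1\cap\cdots\cap H_t\big).
\]
The second factor is an average of normalized permutation characters, so $\theta\in\calM$. By \eqref{eq:product} and Lemma~\ref{lem:component} we have $f^{2b}\le\theta$. Put $w=w_0w_1\cdots w_t$. Taking the mean over $F^*$ gives
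\[
\kappa(\theta)\le w_0^{-1}\kappa_1\cdots\kappa_t\le w^{-c}.
\]

Let $m$ be the largest degree of an alternating $\overline E_j$, with $m=1$ if there is none. The group $\overline G=G/Z$ embeds in the group of automorphisms of $F^*$ that fix $Z$. The number of such automorphisms of $F$ is $\exp(O(\log^2w_0))$. Also $\log|\Aut\overline E_j|\ll\log^2w_j$ unless $\overline E_j$ is alternating, and $\log t!\ll\log^2w$. Hence
\[
\log|\overline G|\ll(m+\log w)\log w .
\]
So \ref{it:a} holds if $m$ is bounded, or if $m$ is at most a sufficiently small fixed power of $w$.

We may therefore assume that $m$ is large and $w\le m^{O(1)}$. Call a component \emph{big} if $\overline E_j=A_{m_j}$ with $m_j\ge\sqrt m$. There are $O(1)$ big components, and their product $N$ is normal. The same count gives
\[
\log|\overline G|\ll m\log m,\qquad\log|G/NZ|\ll\sqrt m\log m .
\]
Put $r=16b$. If some big component has $\phi_j(1)\ge(m_j-1)^r$, we can arrange that $\kappa(\theta)\le m_j^{-r/2}\le m^{-4b}$. Then \ref{it:a} holds.

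Otherwise, by \ref{it:Ras}, each big $E_j$ is $A_{m_j}$, and $\phi_j$ belongs to a partition with first row $m_j-r_j$, where $1\le r_j\le r$. In particular $\phi_j(1)\asymp m_j^{r_j}$. The group $G$ acts on the disjoint union of the natural sets $X_j$ of the big components. By tensor induction, the character $\prod\phi_j$ of $N$ extends to a character $\chi_1$ of $G$. By Gallagher's theorem, $\chi=\chi_1\chi_2$ for an irreducible character $\chi_2$ of $G/N$.

If there is just one big component and $r_j=1$, we are in case \ref{it:b}, because the projective image of $\chi_2$ is a quotient of $G/NZ$.

In the remaining case $\chi_1(1)\gg m^{3/2}$. Let $\psi$ be the permutation character of $G$ on the subsets $Y\subseteq\bigsqcup X_j$ with $|Y\cap X_j|\le r_j$ for all $j$, and put $\theta'=\psi/\psi(1)$. There are $O(1)$ orbits and $\psi(1)\asymp\chi_1(1)$, so $\kappa(\theta')\ll m^{-3/2}$. It remains to see that $\theta'$ is a $(1,O(1))$-majorant.

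The extension of $\phi_j$ to $S_{m_j}$ is a combination, with bounded coefficients, of Young permutation characters with first row at least $m_j-r_j$. Each of these is at most $r_j!$ times the number of invariant subsets of size at most $r_j$. Multiplying over the cycles of $g$ on the big components gives $|\chi_1(g)|\ll\psi(g)$. Thus $f\ll\theta'$.

If $g$ moves a big component, then $f(g)\le1/2$ by \eqref{eq:product}. Otherwise, let $g$ move $\sigma_j$ points of $X_j$. Then $1-\theta'(g)\le\sum r_j\sigma_j/m_j$. By \eqref{eq:product} and the case $r=1$ of \eqref{eq:alt}, we have $\sigma_j/m_j\ll1-f(g)$. So $1-\theta'\ll1-f$, and \ref{it:a} holds. \qed

\section{Artin $L$-functions at $s=1$}\label{sect:L}

Let $K$ be a number field of degree $n$ and $G$ a finite Galois group over $K$. For a character $\chi$ of $G$, put $\lambda(\chi)=\log|L^*(1,\chi)|$. This is additive and invariant under induction.

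\begin{proposition}\label{prop:L}
For $0<\eta\le1$ and every character $\chi$, we have $\lambda(\chi)\le O(\eta\,\calQ(\chi))+O_\eta(n\chi(1))$.
\end{proposition}

For $1<s\le2$ put $\nu_s(\chi)=-\re\frac{L'}{L}(s,\chi)$. By the Euler product, this is the integral of $\re\chi$ against a positive measure on $G$, which we also call $\nu_s$. The Euler product also bounds $L(1+\eta,\chi)^{\pm1}$, so
\begin{equation}\label{eq:integral}
\lambda(\chi)=\int_1^{1+\eta}\Big(\nu_s(\chi)-\frac{\langle\chi,1\rangle}{s-1}\Big)ds+O_\eta(n\chi(1)).
\end{equation}
Let $n_\chi(\rho)$ be the order of $L(s,\chi)$ at a point $\rho$ with $0<\re\rho<1$. Hadamard's formula for Hecke $L$-functions and Brauer induction give an exact formula for $\nu_s(\chi)$. Estimating its conductor and gamma terms, we get
\begin{equation}\label{eq:explicit}
\nu_s(\chi)=\frac{\langle\chi,1\rangle}{s-1}-\sum_\rho n_\chi(\rho)\re\frac1{s-\rho}+O(\calQ(\chi)).
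\end{equation}
For monomial $\chi$ all $n_\chi(\rho)$ are nonnegative. Hence
\begin{equation}\label{eq:stark}
\nu_s(\theta)\le\frac{\kappa(\theta)}{s-1}+O(\calQ(\theta))\qquad(\theta\in\calM).
\end{equation}
With \eqref{eq:integral}, this proves Proposition~\ref{prop:L} for linear characters.

Let $\psi$ be linear. By \cite[Lem.~2.3]{LMO}, $L(s,\psi)$ has at most one zero $\beta$ within distance $c/\calQ(\psi)$ of $1$. Such a zero is simple, and it occurs only if $\psi^2=1$.

\begin{lemma}\label{lem:linear}
For linear $\psi$ and $1<s\le2$, we have
\[
\sum_{\rho\ne\beta}n_\psi(\rho)\re\frac1{s-\rho}\ll\calQ(\psi)\qquad\text{and}\qquad|\lambda(\psi)|\ll\calQ(\psi).
\]
\end{lemma}

\begin{proof}
Put $s_0=1+1/\calQ(\psi)$. For $s\ge s_0$ we have $|\nu_s(\psi)|\le\nu_s(1)\ll\calQ(\psi)$, and \eqref{eq:explicit} gives the first bound. For $s<s_0$, the zero-free disc shows that each term is at most a constant times its value at $s_0$.

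If $\psi^2\ne1$, the second bound follows from \eqref{eq:integral}. If $\psi=1$, the missing lower bound comes from the class number formula and Zimmert's bound $R_K/w_K\gg1$ \cite{Zim}. If $\psi$ is quadratic, write $L(s,\psi)$ as a quotient of two zeta functions.
\end{proof}

\begin{lemma}\label{lem:nonlinear}
Let $\chi$ be faithful and irreducible of degree $d>1$, with a $(b,C)$-majorant $\theta$. Then
\[
|\lambda(\chi)|\le O_{b,C}\big(\eta\,\calQ(\chi)+d\,\kappa(\theta)^{1/b}\log|\overline G|\big)+O_{b,C,\eta}(nd).
\]
\end{lemma}

\begin{proof}
We split the integral in \eqref{eq:integral} at $s_1=1+\eta|\overline G|^{-4}$.

Let $\omega$ be the character by which the centre $Z$ acts. Fix $\rho$, and put $\Theta=\sum n_{\chi'}(\rho)\chi'$, where $\chi'$ runs over the irreducible characters of $G$ above $\omega$. Then $\Theta(1)=n_\omega(\rho)$. The restriction of $\Theta$ to each abelian group $\langle g,Z\rangle$ has nonnegative multiplicities, because these are orders of Hecke $L$-functions. So $|\Theta(g)|\le n_\omega(\rho)$, and
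\[
\sum_{\chi'}n_{\chi'}(\rho)^2\le n_\omega(\rho)^2 .
\]
Thus $|n_\chi(\rho)|\le n_\omega(\rho)$. If $n_\omega(\rho)=1$, then $\Theta$ is a linear character and $n_\chi(\rho)=0$. In particular the exceptional zero of $L(s,\omega)$ does not contribute to \eqref{eq:explicit}. Lemma~\ref{lem:linear} now gives $|\nu_s(\chi)|\ll\calQ(\chi)+\calQ(\omega)$.

An element $g\notin Z$ has two eigenvalues whose ratio is a nontrivial root of unity of order at most $|\overline G|$. Since $d^2\le|\overline G|$, this gives $1-f(g)\ge|\overline G|^{-3}$. Applying \eqref{eq:compare} to $|\overline G|^{-1}\Ind_Z^G\omega$, we get $\calQ(\omega)\le|\overline G|^4\calQ(\chi)$. So the range $s\le s_1$ contributes $O(\eta\,\calQ(\chi))$.

For the other range put $y=s-1$ and $Q_0=\calQ(\chi)/d$. By \eqref{eq:compare}, $\calQ(1)\le Q_0$ and $\calQ(\theta)\le CQ_0$. H\"older's inequality and \eqref{eq:stark} give
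\[
\frac{|\nu_s(\chi)|}{d}\le\nu_s(f)\ll_{b,C}\Big(\frac1y+Q_0\Big)^{1-1/b}\Big(\frac{\kappa(\theta)}y+Q_0\Big)^{1/b}.
\]
For $b=1$ the right-hand side is $\kappa(\theta)/y+Q_0$. For $b\ge2$ it is at most
\[
\frac{\kappa(\theta)^{1/b}}{y}+\frac{(Q_0y)^{1/b}+(Q_0y)^{1-1/b}}{y}+Q_0 .
\]
In both cases its integral over $[s_1,1+\eta]$ is $O_b(\kappa(\theta)^{1/b}\log|\overline G|+1+\eta Q_0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:L}]
Both sides are additive and invariant under induction. So we may assume that $\chi$ is irreducible, primitive and faithful, of degree $d>1$. In case \ref{it:a} of Proposition~\ref{prop:maj}, we apply Lemma~\ref{lem:nonlinear}.

In case \ref{it:b}, if $m\le1/\eta$ then $|\overline G|\le m!\,e^m\ll_\eta1$, and we apply Lemma~\ref{lem:nonlinear} with $\theta=1$. So let $m>1/\eta$, put $d_2=\chi_2(1)$, and let $H$ be a point stabilizer. Then
\[
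\lambda(\chi)=\lambda(\chi_2|_H)-\lambda(\chi_2),\qquad\calQ(\chi_2|_H)=\calQ(\chi)+\calQ(\chi_2).
\]
Wherever $\re\chi/d>1/2$, we have $\re\chi_2/d_2\ge\re\chi/d$. Hence \eqref{eq:compare} applies with $C=4$, and $\calQ(\chi_2)\ll\calQ(\chi)/m\le\eta\,\calQ(\chi)$.

The character $\chi_2$ and all irreducible constituents of $\chi_2|_H$ have projective images of order at most $e^m$. To each of them, apply the linear case or Lemma~\ref{lem:nonlinear} with $\theta=1$. For $\chi_2$ itself, take $\eta=1$ and use Lemma~\ref{lem:linear} if it is linear. We obtain
\[
\lambda(\chi_2|_H)\le O(\eta\,\calQ(\chi))+O_\eta(nmd_2),\qquad|\lambda(\chi_2)|\ll\calQ(\chi_2)+md_2 .
\]
Since $md_2\le2d$, the proposition follows.
\end{proof}

\section{Proof of the main theorems}\label{sect:proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}\eqref{it:class}]
In \eqref{eq:CNF}, we have $R_T\ge c^d$ by part \eqref{it:reg}, $w_T\le8^d$ by Lemma~\ref{lem:cong} with $p=3$, and $|H^1(G,M)|\le2^d$ by Lemma~\ref{lem:H1}. Proposition~\ref{prop:L} with $\eta$ small gives $L^*(1,M)\le C_\epsilon^d\,\frakq(M)^\epsilon$.
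\end{proof}

Theorem~\ref{thm:main} follows from Lemma~\ref{lem:cond} and the case $P=M\otimes\Z_\ell$ of the next statement.

\begin{proposition}\label{prop:summand}
Let $n=[k:\Q]$, let $M$ be a $G_S(k)$-lattice, and let $P$ be a direct summand of the Galois module $M\otimes\Z_\ell$. Then $A=P/\ell P$ satisfies
\[
\dim H^1(G_S(k),A)\le O\big((|S|+n)\dim A\big)+\frac{O(n\rk M)+\log\frakq(M)}{\log\ell}.
\]
\end{proposition}

\begin{proof}
Adding at most $2n$ places, we may assume that $S$ contains those above $\ell$ and $\infty$. Put $A'=\Hom(A,\mu_\ell)$. Each local $H^2$ of $A$ has dimension at most $\dim A$. So the global Euler characteristic formula and Poitou--Tate duality \cite[Ch.~VIII]{NSW} give
\[
\dim H^1(G_S(k),A)\le(1+n+|S|)\dim A+\dim\Sha^1_S(k,A').
\]
Here $\Sha^1_S(k,A')$ consists of the classes in $H^1(G_S(k),A')$ that are trivial at all places of $S$. It is the dual of $\Be_S(k,A)$ \cite[\S8]{Liu}.

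Let $\calT$ be the torus over $X=\operatorname{Spec}\calO_{k,S}$ with character lattice $M$, and let $T$ be the Weil restriction to $\Q$ of its generic fibre. Then $A'$ is a direct summand of $\calT[\ell]$. Consider the Kummer sequence
\[
0\to\calT(X)/\ell\to H^1(G_S(k),\calT[\ell])\to H^1(X,\calT).
\]

Let $L/k$ be the extension cut out by $M$. The part of $\calT(X)/\ell$ that belongs to $A'$ is $W/\ell W$, where $W=\Hom_{\Gal(L/k)}(P,\calO_{L,S}^\times\otimes\Z_\ell)$. By the $S$-unit theorem, $W$ has rank at most $|S|\dim A$. Its torsion subgroup is generated by at most $\dim A$ elements.

The image of $\Sha^1_S(k,A')$ in $H^1(k,\calT)$ is locally trivial at $S$ by definition, and outside $S$ by Lang's theorem. So it lies in $\Sha(T)$. The kernel of $H^1(X,\calT)\to H^1(k,\calT)$ is the $S$-class group of $\calT$ \cite{Nis}, which has order at most $h_T$. Therefore
\[
|\Sha^1_S(k,A')|\le|A|^{|S|+1}\,h_T\,|\Sha(T)|.
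\]
The torus $T$ has dimension $n\rk M$ and conductor $\frakq(M)$. Apply Theorem~\ref{thm:tori}\eqref{it:class} with $\epsilon=1/2$.
\end{proof}

\section{Mordell--Weil groups and presentations}\label{sect:app}

\subsection{Proof of Theorem~\ref{thm:MW}}

Implied constants here depend on $k$ and $B$. Put $G=\Gal(L/k)$, $k'=k(B[2])$ and $R=1+\log\rd(L)$. Let $S$ be the set of places of $k'$ above $2$, $\infty$, the bad primes of $B$, and the primes ramified in $L/k$. A prime ramified in a Galois extension divides the relative discriminant to a power at least $|G|/2$, so $|S|\ll R$.

For a $\Z[G]$-lattice $M$, let $B_M$ be the corresponding twist of $B^{\rk M}$, so that $B_M(k)=(M\otimes B(L))^G$. Over $k'$ it has good reduction outside $S$, and $B_M[2]\simeq(M/2M)^{2\dim B}$. Descent gives
\[
\rk B_M(k)\le2\dim B\cdot\dim H^1(G_S(k'),M/2M)\ll R\rk M .
\]
The last step uses Theorem~\ref{thm:main}, \eqref{eq:rd} and $\rd(Lk')\le\rd(L)\rd(k')$. Hence there is an integer $r\ll R$ with
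\[
\dim\Hom_G(V,B(L)\otimes\Q)\le r\dim V=\dim\Hom_G(V,\Q[G]^r)
\]
for every finite-dimensional $\Q[G]$-module $V$. By semisimplicity, $B(L)\otimes\Q$ is a quotient of $\Q[G]^r$. \qed

\subsection{Proof of Theorem~\ref{thm:pres}}

Implied constants here depend on $k$, $S$ and $\Sigma$. For a prime $\ell$, let $g_\ell$ be the index of the closed subgroup generated by $\ell$ in $\prod_{p\in\Sigma\setminus\{\ell\}}\Z_p^\times$. It is finite, and
\[
g_\ell\ll\prod_{p\in\Sigma\setminus\{\ell\}}p^{\ord_p(\ell^{2(p-1)}-1)}.
\]
By Dirichlet's theorem, the upper density of $\{\ell:g_\ell>y\}$ tends to $0$ as $y\to\infty$. So the set
\[
\Pi=\{\ell\notin\Sigma:\ g_\ell\le\log\ell\}
\]
has density one.

\begin{lemma}\label{lem:lift}
Let $G$ be a $\Sigma$-group and $A$ a simple $\F_\ell[G]$-module. Assume that $\ell\notin\Sigma$ or that $G$ is solvable. Then $A$ embeds in $M/\ell M$ for a $\Z[G]$-lattice $M$ of rank $O(g_\ell\dim A)$. If $\ell\notin\Sigma$, then $A\simeq P/\ell P$ for a direct summand $P$ of $M\otimes\Z_\ell$.
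\end{lemma}

\begin{proof}
Let $\phi$ be the Brauer character of a constituent of $A\otimes\overline\F_\ell$, and let $e$ be the length of its Frobenius orbit. Then $\dim A=e\phi(1)$ and $[\Q(\phi):\Q]\le g_\ell e$.

There is an ordinary irreducible character $\chi$ lifting $\phi$ with $\Q(\chi)=\Q(\phi)$. This is clear if $\ell\notin\Sigma$. For solvable $G$ it follows from Isaacs's canonical form of the Fong--Swan theorem \cite{Isa}, which gives a Galois-stable set of characters that restricts bijectively onto the irreducible Brauer characters. The Schur index of $\chi$ divides $2\prod_{p\in\Sigma}(p-1)$ \cite{Yam}. So a lattice $M$ in the irreducible rational representation containing $\chi$ has the required rank.

Let $P\subseteq M\otimes\Z_\ell$ be a saturated sublattice spanning the irreducible $\Q_\ell$-representation containing $\chi$. All composition factors of $P/\ell P\subseteq M/\ell M$ are isomorphic to $A$, which gives the embedding. If $\ell\nmid|G|$, then $P$ is a direct summand and $P/\ell P$ is simple.
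\end{proof}

Suppose that $G$ is also a quotient of $G_S(k)$. If $\ell\in\Sigma$ and $G$ is solvable, then
\[
\dim H^1(G_S(k),A)\le\rk M+\dim H^1(G_S(k),M/\ell M),
\]
and Theorem~\ref{thm:main} gives
\begin{equation}\label{eq:wild}
\dim H^1(G_S(k),A)\ll\dim A\cdot\log(2\dim A).
\end{equation}
If no place of $S$ lies above $\Sigma$, then $M$ is tamely ramified, and we obtain
\begin{equation}\label{eq:tame}
\dim H^1(G_S(k),A)\ll\dim A .
\end{equation}
Under that hypothesis, \eqref{eq:tame} also holds uniformly for all $\ell\in\Pi$ and all $\Sigma$-groups $G$. This follows from Proposition~\ref{prop:summand}, since $\rk M\ll\dim A\cdot\log\ell$.

By Gaschütz's formula \cite{Gas}, a finite solvable group $G$ is generated by
\[
1+\max_A\big\lceil\dim H^1(G,A)/\dim A\big\rceil
\]
elements, where $A$ runs over its chief factors. These have dimension at most $\log_2|G|$. So \eqref{eq:wild} proves \eqref{it:wild}.

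For \eqref{it:Cl}, let $G=\Gal(L/k)$ and $\ell\in\Pi$. Since $\ell\nmid|G|$, the group $\Hom_G(\Cl(L),A)$ embeds in $H^1(G_S(k),A)$. By \eqref{eq:tame}, the semisimple module $\Cl(L)/\ell$ is a quotient of $\F_\ell[G]^r$, where $r\ll1$ is independent of $\ell$. Nakayama's lemma and the Chinese remainder theorem give \eqref{it:Cl}.

For \eqref{it:fp}, put $\calG=\Gal(K'/k)$ and let $A$ be a simple $\F_\ell[\calG]$-module. Let $N$ be the prime-to-$\ell$ part of the pronilpotent group $\Gal(K'/K)$. Then $H^i(\calG,A)=H^i(\calG/N,A^N)$, and the $\ell$-part of $\Gal(K'/K)$ acts trivially on $A$. So for $i=1,2$ these groups vanish unless $\ell\in\Sigma\cup\Pi$ and $A$ is a $\Gal(K/k)$-module.

In that case the kernel of $G_S(k)\to\calG/N$ has no quotient of order $\ell$. Hence $H^i(\calG,A)$ embeds in $H^i(G_S(k),A)$ for $i=1,2$. By \eqref{eq:tame} and Gaschütz's formula, the prosolvable group $\calG$ is finitely generated. Liu \cite[\S9]{Liu} proved that
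\[
\dim H^2(G_S(k),A)\le\dim H^1(G_S(k),A)+O_k(\dim A).
\]
So $\dim H^2(\calG,A)\ll\dim A$ for all simple modules $A$. By Lubotzky's criterion \cite{Lub}, a finitely generated profinite group with this property is finitely presented. \qed

\end{document}
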